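\documentclass{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lev}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\it Proof.\,}}{\hfill $\Box$\par\vspace{2.5mm}}
\numberwithin{equation}{section}

\begin{document}
\begin{frontmatter}

\title{The Serre problem with bounded fibres: annuli, sections and thin bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that if $D\subset\C^n$ is a bounded pseudoconvex domain and $g$ is an automorphism of $D$ with Kobayashi translation length $\ell(g)$, then the $D$-bundle with monodromy $g$ over an annulus of modulus $m$ is Stein whenever $m\,\ell(g)\leq 2\pi^2$. The constant is best possible. Thus Siu's conjecture on the Serre problem, which is false in general, holds over all sufficiently thin annuli. It is also proved that a $D$-bundle over a Stein manifold of any dimension is Stein if it has a holomorphic section or multisection, and that every $D$-bundle over a Stein manifold becomes Stein after a change of the Stein structure of the base. Nothing is assumed about the boundary or the topology of $D$.
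\end{abstract}

\end{frontmatter}

\section{Introduction}

The aim of this article is to give conditions on the base and on the monodromy under which a holomorphic fibre bundle is Stein when its fibre is an arbitrary bounded pseudoconvex domain $D\subset\C^n$. Siu conjectured that a Stein base is enough, and C\oe ur\'e and L\oe b disproved this. We will show that the conjecture is true in three situations. The first is that of an annulus whose closed geodesic, in the hyperbolic metric, is at least as long as the Kobayashi translation length of the monodromy. This bound is sharp. The second is that of a bundle, over any Stein base, which has a holomorphic section or multisection. The third needs no hypothesis on the bundle: if the Stein base has dimension different from two, then it can be shrunk by an isotopy to a Stein domain over which the bundle is Stein, and a slightly weaker statement holds in dimension two. All three results follow from one criterion. It asks that the growth of the K\"ahler--Einstein potential of $D$ along an orbit of the monodromy be dominated by a plurisuperharmonic function on a covering of the base.

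The theorem on annuli (Theorem~\ref{annulus}) is stated in Section~\ref{annsec}, together with earlier work and an example showing its sharpness. Section~\ref{critsec} fixes the notation and states the criterion (Theorem~\ref{criterion}). The results for general Stein bases (Theorems~\ref{section} and~\ref{soft}) are presented in Section~\ref{appsec}. Section~\ref{estsec} contains the growth estimates on which the proofs rest. The criterion is proved in Section~\ref{critproof}, its applications in Section~\ref{appproof}, and the theorem on annuli in Section~\ref{annproof}.

\section{Siu's conjecture over annuli}\label{annsec}

Serre \cite{serre} asked in 1953 whether a holomorphic fibre bundle with Stein base and Stein fibre is Stein. Skoda \cite{skoda} and Demailly \cite{demailly1,demailly2} found counterexamples with fibre $\C^2$. The answer is positive if the fibre is hyperconvex (Stehl\'e \cite{stehle}), a bounded pseudoconvex domain with vanishing first Betti number (Siu \cite{siu}), or an open Riemann surface (Mok \cite{mok}). Siu conjectured that it is positive for every bounded pseudoconvex domain. C\oe ur\'e and L\oe b \cite{coeureloeb} then constructed a non-Stein bundle over $\C^*$ whose fibre is a bounded Reinhardt domain in $\C^2$. Reinhardt fibres were studied further by Pflug and Zwonek \cite{pflugzwonek} and by Oeljeklaus and Zaffran \cite{oz}.

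For $0<m\leq\infty$ consider the annulus of modulus $m$ and its covering strip,
\[
A_m=\{w:e^{-m/2}<|w|<e^{m/2}\},\qquad S_m=\{t:|\Im t|<m/4\pi\},
\]
where $w=e^{2\pi i t}$. If $g$ is an automorphism of $D$, let $E_m(D,g)$ be the quotient of $S_m\times D$ by the group generated by $(t,z)\mapsto(t+1,gz)$. It is a $D$-bundle over $A_m$. Zaffran \cite{zaffran} showed that the modulus decides the matter in the Reinhardt case. If $D\subset(\C^*)^n$ is a Stein Reinhardt domain invariant under the monomial map $g$ with matrix $M\in GL_n(\Z)$, then
\begin{equation}\label{zaf}
E_m(D,g)\ \text{is Stein}\quad\Longleftrightarrow\quad m\log r(M)\leq 2\pi^2,
\end{equation}
where $r(M)$ is the larger of the spectral radii of $M$ and $M^{-1}$. On this evidence he suggested that Siu's conjecture may survive in a modified form. The problem raised by \eqref{zaf} is whether $E_m(D,g)$ is Stein for small $m$ for \emph{every} bounded pseudoconvex $D$, and what replaces $\log r(M)$ when there is no matrix.

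Let $k$ be the Kobayashi distance of $D$, normalized so that on the unit disc $k(0,a)=\log\frac{1+|a|}{1-|a|}$. Fix $o\in D$, write $J_\varphi$ for the complex Jacobian determinant of $\varphi\in\Aut(D)$, and put
\[
\ell(g)=\lim_{j\to\infty}\frac{k(o,g^jo)}{j},\qquad
\kappa(g)=\limsup_{|j|\to\infty}\frac{1}{|j|}\log^+\log^+\frac{1}{|J_{g^j}(o)|}.
\]
The translation length $\ell(g)$ exists by subadditivity, and $\ell(g)\leq k(o,go)<\infty$.

\begin{theorem}\label{annulus}
Let $D\subset\C^n$ be a bounded pseudoconvex domain, let $g\in\Aut(D)$, and let $0<m\leq\infty$. Then $\kappa(g)\leq\ell(g)$, and $E_m(D,g)$ is Stein if $m\,\kappa(g)\leq2\pi^2$. In particular, $E_m(D,g)$ is Stein whenever
\[
m\,\ell(g)\leq 2\pi^2 .
\]
Here $\infty\cdot0$ is read as $0$.
\end{theorem}

The proof is given in Section~\ref{annproof}. The number $2\pi^2/m$ is the length of the closed geodesic of $A_m$ in the complete metric of curvature $-1$. For a monomial map one has $\log|J_{g^j}(o)|=O(1+\|M^j\|)$, so that $\kappa(g)\leq\log r(M)$. Hence Theorem~\ref{annulus} contains the sufficiency part of \eqref{zaf} for bounded $D$.

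The domains of C\oe ur\'e and L\oe b show that $2\pi^2$ cannot be replaced by a larger constant. Let $M\in SL_2(\Z)$ have eigenvalues $\lambda>1$ and $1/\lambda$, and let $\Omega\subset\R^2$ be an open cone spanned by two corresponding eigenvectors. After a change of basis of $\Z^2$ we may assume that $\Omega$ lies in the positive quadrant. Then $D=(\R^2+i\Omega)/\Z^2$ is identified by the exponential map with a bounded pseudoconvex Reinhardt domain, and $M$ induces a monomial automorphism $g$. The tube $\R^2+i\Omega$ is a product of two half-planes on which $M$ acts by $(\zeta_1,\zeta_2)\mapsto(\lambda\zeta_1,\zeta_2/\lambda)$. Therefore $\ell(g)\leq\log\lambda$. By \eqref{zaf} the bundle is not Stein when $m\log\lambda>2\pi^2$. It follows that $\ell(g)=\log\lambda$, and that for this pair the condition of Theorem~\ref{annulus} is also necessary. It is not necessary for every pair, since bundles with hyperconvex fibre are always Stein.

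\section{A Stein criterion}\label{critsec}

The use of an invariant volume form in the Serre problem goes back to Siu \cite{siu} and to Mok and Yau \cite{mokyau}. The logarithm of its density changes under an automorphism by a pluriharmonic function, and the difficulty is to control these functions along the monodromy. We will do this by Harnack's inequality, with no appeal to the topology of $D$. First we recall the notation and the facts that are needed.

From now on $D\subset\C^n$ is a bounded pseudoconvex domain with a base point $o$. The Levi form of a smooth function $u$ is written $\Lev u(\xi)=\sum u_{j\bar k}\xi_j\bar\xi_k$. The function $u$ is plurisuperharmonic if $\Lev u\leq0$. A continuous function is strictly plurisubharmonic if it is locally the sum of a plurisubharmonic function and a smooth function with positive definite Levi form. By Narasimhan's theorem \cite{narasimhan}, a complex manifold with a continuous strictly plurisubharmonic exhaustion function is Stein.

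By Cheng and Yau \cite{chengyau} and Mok and Yau \cite{mokyau}, $D$ has a unique complete K\"ahler--Einstein metric $(g_{j\bar k})$ of Ricci curvature $-1$. It is invariant under $\Aut(D)$, and $\log\det(g_{j\bar k})$ is a potential for it. Mok and Yau also proved that
\[
\det(g_{j\bar k})\geq c\,\delta^{-2}(\log\delta)^{-2}
\]
near $\partial D$, where $\delta$ is the distance to the boundary and $c>0$. Adding a constant to $\log\det(g_{j\bar k})$, we obtain a smooth strictly plurisubharmonic exhaustion function $\psi:D\to[1,\infty)$ such that
\begin{equation}\label{cocycle}
\psi\circ\varphi=\psi-2\log|J_\varphi|\qquad(\varphi\in\Aut(D)).
\end{equation}
In particular $\psi\circ\varphi-\psi$ is pluriharmonic. No other property of $\psi$ will be used.

The transition functions of a holomorphic bundle with fibre $D$ are locally constant (see \cite{royden}). Every such bundle $\pi:E\to X$ over a connected manifold therefore has the form
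\begin{equation}\label{flat}
E=(\widetilde X\times D)/\Gamma,\qquad \gamma(t,z)=(\gamma t,\gamma z).
\end{equation}
Here $p:\widetilde X\to X$ is a Galois covering with group $\Gamma$, and $\Gamma$ acts on $D$ through a homomorphism into $\Aut(D)$, the monodromy. We allow $X$ and $\widetilde X$ in \eqref{flat} to be disconnected, so that the restriction $E|_U$ to an open set $U\subset X$ is of the same form, with $\widetilde U=p^{-1}(U)$. Functions and metrics on $X$ are lifted to $\widetilde X$ and $E$ without change of notation.

A smooth function $h:\widetilde X\to(0,\infty)$ will be called a \emph{majorant} for $E$ if
\begin{itemize}
\item[(M1)] $h$ is plurisuperharmonic;
\item[(M2)] $|d\log h|$ is bounded on $p^{-1}(K)$ for every compact set $K\subset X$;
\item[(M3)] for every $t\in\widetilde X$ there is $c>0$ such that $h(\gamma t)\geq c\,\psi(\gamma o)$ for all $\gamma\in\Gamma$.
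\end{itemize}
The norm in (M2) is taken in any Hermitian metric on $X$. If $h$ is pluriharmonic, then (M2) follows from Harnack's inequality.

\begin{theorem}\label{criterion}
Let $E$ be a bundle of the form \eqref{flat} over a Stein manifold $X$. If $E$ has a majorant, then $E$ is Stein.
\end{theorem}

This theorem is proved in Sections~\ref{estsec} and~\ref{critproof}.

\section{Applications to bundles over general Stein bases}\label{appsec}

The positive results quoted in Section~\ref{annsec} restrict the fibre and allow every bundle. In this section the fibre is any bounded pseudoconvex domain, and the base $B$ is a connected Stein manifold of any dimension.

A \emph{multisection} of $\pi:E\to B$ is a closed analytic set $\Sigma\subset E$ such that $\pi|_\Sigma:\Sigma\to B$ is proper, surjective and has finite fibres. The image of a holomorphic section is an example. Over a compact base of positive dimension a multisection prevents $E$ from being Stein; for recent criteria over compact Riemann surfaces see Takakura \cite{takakura}. Over a Stein base it has the opposite effect.

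\begin{theorem}\label{section}
Let $E$ be a holomorphic fibre bundle over a Stein manifold whose fibre is a bounded pseudoconvex domain in $\C^n$. If $E$ has a holomorphic section, or more generally a multisection, then $E$ is Stein.
\end{theorem}

Thus no counterexample to Siu's conjecture has a multisection. As another consequence, if a group $\Gamma\subset\Aut(D)$ acts freely and properly discontinuously and $D/\Gamma$ is Stein, then $(D\times D)/\Gamma$ is Stein, because the diagonal gives a section. The boundedness of the fibre cannot be dropped. Indeed, the bundle $E_\infty((\C^*)^2,g)$ with $g$ monomial has the constant section $(1,1)$, but by \eqref{zaf} it is not Stein if $r(M)>1$.

The next theorem extends the qualitative part of Theorem~\ref{annulus} from annuli to all Stein bases. It shows that Siu's conjecture never fails for a reason that depends only on the fibre, the monodromy and the topology of the base.

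\begin{theorem}\label{soft}
Let $E$ be a holomorphic fibre bundle over a Stein manifold $B$ whose fibre is a bounded pseudoconvex domain in $\C^n$. Then there are a Stein manifold $B'$ and a homeomorphism $\phi:B\to B'$ such that the bundle $E'$ over $B'$, with the same fibre and with the monodromy of $E$ transported by $\phi$, is Stein. If $\dim B\neq2$, then $B'$ can be chosen as a domain in $B$, isotopic to $B$, and $E'=E|_{B'}$.
\end{theorem}

Besides Theorem~\ref{criterion}, the proof uses the soft Oka principle of Forstneri\v c and Slapar, which is the source of the distinction in dimension two.

\begin{theorem}[\cite{fs}]\label{fsthm}
Let $f_0:B\to Y$ be a continuous map from a Stein manifold to a complex manifold. Then there are a Stein manifold $B'$, a homeomorphism $\phi:B\to B'$ and a holomorphic map $f:B'\to Y$ such that $f\circ\phi$ is homotopic to $f_0$. If $\dim B\neq2$, then one can take for $B'$ a domain in $B$, and for $\phi$ a diffeomorphism which is isotopic to the identity as a map into $B$.
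\end{theorem}

Theorems~\ref{section} and~\ref{soft} are proved in Section~\ref{appproof}. We close this section with a consequence of Theorem~\ref{annulus}.

\begin{corollary}
Suppose that the monodromy group of a $D$-bundle $E$ over a Stein manifold $B$ is infinite cyclic, with generator $g$. If $\kappa(g)=0$, and in particular if $\ell(g)=0$, then $E$ is Stein.
\end{corollary}

\begin{proof}
The monodromy is $\gamma\mapsto g^{\chi(\gamma)}$ for a homomorphism $\chi:\pi_1(B)\to\Z$. Since $H^1(B,\mathcal O)=0$, the exponential sequence gives a holomorphic map $f:B\to\C^*$ inducing $\chi$. Then $E$ is isomorphic to $f^*E_\infty(D,g)$, which is a closed submanifold of $B\times E_\infty(D,g)$. This product is Stein by Theorem~\ref{annulus}.
\end{proof}

\section{Estimates on translates of the K\"ahler--Einstein potential}\label{estsec}

By \eqref{cocycle}, the functions $\psi\circ\varphi$ have a common lower bound and a common Levi form. Such a family behaves like a family of positive pluriharmonic functions. We state this in general form, since it will also be used on the base.

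\begin{lemma}\label{harnack}
Let $Z$ be a connected Hermitian manifold with Kobayashi pseudodistance $k$, let $o\in Z$, and let $u_0$ be a smooth real function on $Z$. Denote by $\mathcal F$ the set of all smooth functions $u\geq1$ on $Z$ such that $u-u_0$ is pluriharmonic.
\begin{itemize}
\item[\rm(a)] For every compact set $K\subset Z$ there is a constant $C$ such that, for all $u\in\mathcal F$,
\[
C^{-1}u(o)\leq u\leq C\,u(o)\quad\text{and}\quad|du|\leq C\,u\quad\text{on }K.
\]
\item[\rm(b)] For all $x,y\in Z$ and $\delta>0$ there is a constant $C$ such that, for all $u\in\mathcal F$,
\[
u(y)\leq e^{k(x,y)+\delta}\,u(x)+C.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Omega\Subset Z$ be a domain and put $A=\sup_\Omega|u_0|$. For $u\in\mathcal F$ the function $\hat u=u-u_0+A$ is pluriharmonic, and
\begin{equation}\label{hat}
1\leq u\leq\hat u\leq u+2A\leq(1+2A)\,u\quad\text{on }\Omega.
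\end{equation}

For (a), choose $\Omega\supset K\cup\{o\}$. Harnack's inequality and the gradient estimate for positive harmonic functions, applied in coordinate balls, give the two assertions for $\hat u$. By \eqref{hat} and $du=d\hat u+du_0$, they hold for $u$ as well.

For (b), choose points $x=x_0,x_1,\ldots,x_s=y$ and holomorphic maps $f_j$ of the unit disc into $Z$ with $f_j(0)=x_{j-1}$, $f_j(a_j)=x_j$ and
\[
\prod_{j=1}^s\frac{1+|a_j|}{1-|a_j|}<e^{k(x,y)+\delta}.
\]
Replacing $f_j(\zeta)$ by $f_j(r\zeta)$ and $a_j$ by $a_j/r$, with $r<1$ close to $1$, we may assume that all the discs lie in a domain $\Omega\Subset Z$. Harnack's inequality for the positive harmonic function $\hat u\circ f_j$ gives
\[
\hat u(x_j)\leq\frac{1+|a_j|}{1-|a_j|}\,\hat u(x_{j-1}).
\]
Hence $u(y)\leq\hat u(y)\leq e^{k(x,y)+\delta}(u(x)+2A)$.
\end{proof}

The lemma applies to $Z=D$, $u_0=\psi$ and $u=\psi\circ\varphi$, with constants independent of $\varphi\in\Aut(D)$. The exact factor in part (b) is what gives the sharp constant in Theorem~\ref{annulus}.

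\begin{lemma}\label{growth}
For every $g\in\Aut(D)$,
\[
\kappa(g)=\limsup_{|j|\to\infty}\frac{\log\psi(g^jo)}{|j|}\leq\ell(g).
\]
\end{lemma}

\begin{proof}
By \eqref{cocycle} and $\psi\geq1$,
\[
2\log^+\frac1{|J_{g^j}(o)|}\leq\psi(g^jo)\leq\psi(o)+2\log^+\frac1{|J_{g^j}(o)|},
\]
which proves the equality. Fix an integer $N\geq1$ and $\delta>0$, and put $k_N=k(o,g^No)=k(o,g^{-N}o)$. Apply Lemma~\ref{harnack}(b) with $x=o$, $y=g^{\pm N}o$ and $u=\psi\circ g^j$. This gives
\[
\psi(g^{j\pm N}o)\leq e^{k_N+\delta}\,\psi(g^jo)+C\qquad(j\in\Z),
\]
where $C$ does not depend on $j$. By iteration,
\[
\psi(g^{r+qN}o)\leq C'(|q|+1)\,e^{|q|(k_N+\delta)}\qquad(0\leq r<N,\ q\in\Z).
\]
Therefore $\kappa(g)\leq(k_N+\delta)/N$, and we let $N\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{critproof}

We begin with a standard reduction to relatively compact parts of the base.

\begin{lemma}\label{union}
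Let $\pi:E\to X$ be a holomorphic fibre bundle, and let $\rho$ be a smooth plurisubharmonic exhaustion function of $X$. If $E|_{\{\rho<c\}}$ is Stein for every $c$, then $E$ is Stein.
\end{lemma}

\begin{proof}
For $c<c'$, the manifold $E|_{\{\rho<c\}}$ is a sublevel set of the plurisubharmonic function $\rho\circ\pi$ on the Stein manifold $E|_{\{\rho<c'\}}$. It is therefore Runge in it. An increasing union of a sequence of Stein open sets, each Runge in the next, is Stein \cite{stein}.
\end{proof}

Let $h$ be a majorant for $E$. Choose a smooth strictly plurisubharmonic exhaustion function $\rho\geq0$ on $X$, and use the metric $|\xi|^2=\Lev\rho(\xi)$. Fix $c$ and put $V=\{\rho<c\}$. By Lemma~\ref{union} it is enough to prove that $E|_V$ is Stein. By (M2) there is a constant $C_0$ such that
\begin{equation}\label{grad}
|\partial h(\xi)|\leq C_0\,h\,|\xi|\quad\text{on }\widetilde V.
\end{equation}

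\medskip

\textit{Step 1. A majorant of faster growth.} Put
\[
K=6C_0^2+1,\qquad\mu=e^{K\rho}\geq1,\qquad H=h^{1+\varepsilon}e^{-\varepsilon\mu},
\]
where $0<\varepsilon\leq1$. We claim that $H$ is plurisuperharmonic on $\widetilde V$ if $\varepsilon$ is small enough.

For a tangent vector $\xi$ write $\eta=\partial h(\xi)/h$ and $\nu=\partial\mu(\xi)$. Then
\[
\Lev\mu(\xi)=K\mu|\xi|^2+|\nu|^2/\mu,
\]
and $\Lev(\log h)(\xi)\leq-|\eta|^2$ by (M1). Hence
\begin{align*}
\frac{\Lev H(\xi)}{H}&=\Lev(\log H)(\xi)+|\partial\log H(\xi)|^2\\
&\leq-(1+\varepsilon)|\eta|^2-\varepsilon\Lev\mu(\xi)+|(1+\varepsilon)\eta-\varepsilon\nu|^2\\
&\leq\varepsilon\left(2|\eta|^2+4|\eta||\nu|+\varepsilon|\nu|^2-\Lev\mu(\xi)\right).
\end{align*}
Since $4|\eta||\nu|\leq4\mu|\eta|^2+|\nu|^2/\mu$, it follows from \eqref{grad} that
\[
\frac{\Lev H(\xi)}{H}\leq\varepsilon\left(6\mu|\eta|^2-K\mu|\xi|^2+\varepsilon|\nu|^2\right)\leq\varepsilon\left(\varepsilon|\nu|^2-|\xi|^2\right).
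\]
The quotient $|\nu|/|\xi|$ is bounded on the compact set $\overline V$, and the claim follows. We fix such an $\varepsilon$.

\medskip

\textit{Step 2. An invariant plurisubharmonic function.} Let $\lambda=1+2/\varepsilon$, and define on $\widetilde V\times D$
\[
F_\gamma(t,z)=\frac{\psi(\gamma z)^\lambda}{H(\gamma t)^{\lambda-1}},\qquad W=\sup_{\gamma\in\Gamma}F_\gamma.
\]
The function $W$ is $\Gamma$-invariant. The function $(a,b)\mapsto a^\lambda b^{1-\lambda}$ is convex on the positive quadrant and decreasing in $b$. Moreover $\Lev H\leq0$, and $\Lev(\psi\circ\gamma)=\Lev\psi$ by \eqref{cocycle}. The chain rule therefore gives
\begin{equation}\label{levi}
\Lev F_\gamma\geq\lambda\left(\frac{\psi(\gamma z)}{H(\gamma t)}\right)^{\lambda-1}\Lev\psi,
\end{equation}
where $\psi$ is regarded as a function of $(t,z)$.

Let $N\subset\widetilde V\times D$ be a product of two closed coordinate balls centred at $(t_0,z_0)$, and put $h_\gamma=h(\gamma t_0)$. In the rest of this step, positive constants may depend on $N$ but not on $\gamma$. By \eqref{grad} and the boundedness of $\mu$ on $V$,
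\begin{equation}\label{Hcomp}
C^{-1}h_\gamma^{1+\varepsilon}\leq H(\gamma t)\leq C\,h_\gamma^{1+\varepsilon}\quad\text{on }N.
\end{equation}
By Lemma~\ref{harnack}(a) and (M3),
\begin{equation}\label{psicomp}
1\leq\psi(\gamma z)\leq C\,\psi(\gamma o)\leq C'h_\gamma\quad\text{on }N.
\end{equation}
Since $\lambda-(1+\varepsilon)(\lambda-1)=-1$, these inequalities yield
\begin{equation}\label{decay}
F_\gamma\leq C''/h_\gamma\quad\text{on }N.
\end{equation}
By \eqref{psicomp} the numbers $h_\gamma$ are bounded away from zero, so $W$ is bounded on $N$. The gradients of the functions $\log F_\gamma$ are uniformly bounded on $N$, by Lemma~\ref{harnack}(a) and \eqref{grad}. Hence $W$ is continuous.

The term $F_1$ corresponding to the identity of $\Gamma$ has a positive minimum on $N$. By \eqref{decay} there is thus a number $R$ such that
\[
W=\sup\{F_\gamma:h_\gamma\leq R\}\quad\text{on }N.
\]
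For these $\gamma$, inequalities \eqref{levi} and \eqref{Hcomp} give $\Lev F_\gamma\geq a\,\Lev\psi$ on $N$, with one constant $a>0$. Consequently $W-a\psi$ is plurisubharmonic in the interior of $N$.

\medskip

\textit{Step 3. The exhaustion function.} The function
\[
\Phi=W-\log(c-\rho)
\]
descends to a continuous function on $E|_V$. In the interior of $N$ it is the sum of the plurisubharmonic function $W-a\psi$ and the function $a\psi(z)-\log(c-\rho(t))$, whose Levi form is positive definite. So $\Phi$ is strictly plurisubharmonic.

Since $W>0$, every sublevel set of $\Phi$ lies over a compact subset of $V$. For $t$ in a compact subset of $\widetilde V$ we have $W(t,z)\geq F_1(t,z)\geq a'\psi(z)^\lambda$ with $a'>0$, and $\psi$ is an exhaustion function of $D$. The sets $\{\Phi\leq s\}$ are therefore compact. By Narasimhan's theorem $E|_V$ is Stein. \hfill$\Box$\par\vspace{2.5mm}

\section{Proofs of Theorems \ref{section} and \ref{soft}}\label{appproof}

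In both proofs $p:\widetilde B\to B$ is the universal covering, $\Gamma=\pi_1(B)$, and $E=(\widetilde B\times D)/\Gamma$.

\medskip

\textit{Proof of Theorem \ref{section}.} Let $\Sigma$ be a multisection. The images of its countably many irreducible components are analytic subsets of $B$, so one of these components maps onto $B$. Replace $\Sigma$ by that component. Then $\Sigma\to B$ is a branched covering with a finite number $s$ of sheets.

The preimage of $\Sigma$ in $\widetilde B\times D$ is $\Gamma$-invariant. Let $z_1(t),\ldots,z_s(t)\in D$ be its points over $t\in\widetilde B$, repeated according to multiplicity. This unordered tuple depends continuously on $t$, and outside a proper analytic subset the $z_j$ can locally be chosen holomorphic. The tuple over $\gamma t$ is $\gamma z_1(t),\ldots,\gamma z_s(t)$. Define
\[
h_0(t)=\sum_{j=1}^s\psi(z_j(t)).
\]
Then $h_0\geq1$ is continuous, and
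\[
h_0(\gamma t)-h_0(t)=\sum_{j=1}^s(\psi\circ\gamma-\psi)(z_j(t)).
\]
By \eqref{cocycle} this continuous function is pluriharmonic outside a proper analytic subset. It is therefore pluriharmonic on all of $\widetilde B$.

Let $(\chi_i)$ be a smooth partition of unity on $B$, subordinate to a locally finite cover by open sets on which $p$ has holomorphic sections $\sigma_i$. Put $\rho_0=\sum_i\chi_i\,h_0\circ\sigma_i$, a continuous function on $B$. Locally $\sigma_i\circ p$ is an element of $\Gamma$. Hence
\[
h_1:=h_0-\rho_0=\sum_i\chi_i\,(h_0-h_0\circ\sigma_i\circ p)
\]
is smooth on $\widetilde B$. Since $h_1\circ\gamma-h_1=h_0\circ\gamma-h_0$ is pluriharmonic, $\Lev h_1$ is the lift of a smooth Hermitian form on $B$.

Let $\rho$ be a smooth strictly plurisubharmonic exhaustion function of $B$, and let $U=\{\rho<c\}$. Choose $A$ such that $\Lev h_1\leq A\,\Lev\rho$ over the compact set $\overline U$, and let $A'$ be the maximum of $\rho_0+A\rho$ on $\overline U$. We claim that
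\[
h=h_1-A\rho+A'
\]
is a majorant for $E|_U$.

By construction $h$ is smooth and plurisuperharmonic on $\widetilde U$, and $h\geq h_0\geq1$ there. If $Q\subset\widetilde U$ is a coordinate ball, then each function $h\circ\gamma$ is at least $1$ on $Q$ and differs from $h$ by a pluriharmonic function. Lemma~\ref{harnack}(a) with $Z=Q$ shows that $|d\log(h\circ\gamma)|$ is bounded on compact subsets of $Q$, uniformly in $\gamma$. This is (M2). Finally, Lemma~\ref{harnack}(a) with $Z=D$ gives, for fixed $t\in\widetilde U$,
\[
h(\gamma t)\geq h_0(\gamma t)\geq\psi(\gamma z_1(t))\geq C^{-1}\psi(\gamma o),
\]
which is (M3).

Since $U$ is Stein, $E|_U$ is Stein by Theorem~\ref{criterion}. As $c$ was arbitrary, Lemma~\ref{union} completes the proof. \hfill$\Box$\par\vspace{2.5mm}

\textit{Proof of Theorem \ref{soft}.} We first construct a majorant over a thin complex neighbourhood of a totally real copy of $B$, and then pull it back.

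Embed $B$ as a closed smooth submanifold of some $\R^q$, and let $T\subset\R^q$ be an open tubular neighbourhood. Then $\pi_1(T)=\Gamma$. On the universal covering $\widetilde T$ we use the local coordinates $x$ lifted from $\R^q$. By lifting a partition of unity, choose a smooth function $\theta\geq0$ on $\widetilde T$ whose support is proper over $T$ and which satisfies $\sum_\gamma\theta(\gamma^{-1}x)=1$. Put
\[
h_0(x)=\sum_{\gamma\in\Gamma}\theta(\gamma^{-1}x)\,\psi(\gamma o).
\]
For each compact set $Q\subset\widetilde T$ there is a finite set $S\subset\Gamma$ such that
\[
h_0(\gamma x)=\sum_{\beta\in S}\theta(\beta^{-1}x)\,\psi(\gamma\beta o)
\]
for all $\gamma\in\Gamma$ and all $x$ near $Q$. By Lemma~\ref{harnack}(a), applied to $\psi\circ\gamma$ at the finitely many points $\beta o$, each $\psi(\gamma\beta o)$ is comparable to $\psi(\gamma o)$, uniformly in $\gamma$. It follows that
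\begin{equation}\label{h0}
C_Q^{-1}\psi(\gamma o)\leq h_0(\gamma x)\leq C_Q\,\psi(\gamma o)\qquad(x\in Q,\ \gamma\in\Gamma).
\end{equation}
It also follows that the first and second derivatives of $h_0$, divided by $h_0$, are bounded over each compact subset of $T$. In particular there is a smooth function $A>0$ on $T$ such that the real Hessian of $h_0$ is at most $Ah_0$ times the identity.

On $\widetilde T\times\R^q$, with complex coordinates $x+iy$, define
\[
h(x+iy)=h_0(x)\left(1-A(x)|y|^2\right).
\]
We have $\Lev h_0(\xi)\leq\frac14Ah_0|\xi|^2$ and $\Lev(|y|^2)(\xi)=\frac12|\xi|^2$. Hence, for $|y|\leq1$,
\[
\frac{\Lev h(\xi)}{h_0}\leq\left(-\frac{A}{4}+O(|y|)\right)|\xi|^2,
\]
where the implied constant is bounded over compact subsets of $T$. So there is a continuous function $r:T\to(0,1]$ such that $A|y|^2<1/2$ and $\Lev h\leq0$ over the domain
\[
Y=\{x+iy:x\in T,\ |y|<r(x)\}\subset\C^q.
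\]
The inclusion $B\subset Y$ is a homotopy equivalence. By \eqref{h0} and the bounds on the derivatives of $h_0$, the function $h$ satisfies (M1)--(M3) on the universal covering $\widetilde Y$.

Apply Theorem~\ref{fsthm} to the inclusion $B\to Y$. We obtain a homeomorphism $\phi$ onto a Stein manifold $B'$ and a holomorphic map $f:B'\to Y$. Identify $\pi_1(B')$ with $\Gamma$ by means of $\phi$. Since $f\circ\phi$ is homotopic to the inclusion, $f$ has a $\Gamma$-equivariant holomorphic lift $\tilde f:\widetilde{B'}\to\widetilde Y$. Conditions (M1)--(M3) pass from $h$ to $h\circ\tilde f$. Thus $E'=(\widetilde{B'}\times D)/\Gamma$ has a majorant, and it is Stein by Theorem~\ref{criterion}.

If $\dim B\neq2$, we take $B'\subset B$ and $\phi$ isotopic to the identity. Then $E'$ and $E|_{B'}$ have the same monodromy, up to conjugation, and so they are isomorphic. \hfill$\Box$\par\vspace{2.5mm}

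\section{Proof of Theorem \ref{annulus}}\label{annproof}

The inequality $\kappa(g)\leq\ell(g)$ is contained in Lemma~\ref{growth}. Suppose that $m\,\kappa(g)\leq2\pi^2$, and let $0<m'<m$. Then
\[
b:=2\pi^2/m'>\kappa(g).
\]
On $S_{m'}$ we have $b\,|\Im t|<\pi/2$. Therefore
\[
h(t)=\Re\cosh(bt)=\cosh(b\Re t)\cos(b\Im t)
\]
is a positive harmonic function on $S_{m'}$, and it satisfies (M1) and (M2). For fixed $t\in S_{m'}$ there is $c>0$ such that $h(t+j)\geq c\,e^{b|j|}$ for all $j\in\Z$. On the other hand, Lemma~\ref{growth} gives $\psi(g^jo)\leq Ce^{b|j|}$. Thus (M3) holds, and $E_{m'}(D,g)$ is Stein by Theorem~\ref{criterion}.

The annuli $A_{m'}$ with $m'<m$ are the non-empty sublevel sets of a smooth subharmonic exhaustion function of $A_m$, namely of a suitable even convex function of $\log|w|$. By Lemma~\ref{union}, $E_m(D,g)$ is Stein. \hfill$\Box$\par\vspace{2.5mm}

\end{document}
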